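\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\op}[1]{\operatorname{#1}}
\def\SL{\op{SL}}
\def\SU{\op{SU}}
\def\SO{\op{SO}}
\def\Sp{\op{Sp}}
\def\Hom{\op{Hom}}
\def\End{\op{End}}
\def\diam{\op{diam}}
\def\supp{\op{supp}}
\def\ord{\op{ord}}
\def\rk{\op{rk}}
\def\codim{\op{codim}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\frakC{\mathfrak{C}}
\def\tV{\widetilde V}

\begin{document}

\title{Babai's conjecture for random pairs of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two random elements of a nonabelian finite simple group $G$ generate it with diameter $(\log|G|)^{O(1)}$, with probability tending to $1$ as $|G|\to\infty$. There is no restriction on the rank or on the field. For classical groups of dimension $n$ over $\F_q$ with $q\geq n^C$ we obtain the optimal bound $O(\log|G|)$, with an absolute implied constant.

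The classification of finite simple groups is needed only to list the groups. In particular, we obtain a classification-free proof of Dixon's conjecture for every family of classical groups.
\end{abstract}

\maketitle

\section{Introduction}

Almost every pair of elements of a large nonabelian finite simple group $G$ generates it. This is Dixon's conjecture, established in \cite{dixon,KL,LS95}. How long must words in the two elements be before they cover $G$? Write $\diam(x,y)$ for the diameter of the Cayley graph of $G$ with respect to $\{x^{\pm1},y^{\pm1}\}$, which is infinite if $\langle x,y\rangle\neq G$. Counting words shows that $\diam(x,y)\gg\log|G|$. Babai's conjecture \cite{BS} predicts the upper bound $(\log|G|)^{O(1)}$ for every generating set. We prove this prediction for almost all pairs.

\begin{theorem}\label{thm:simple}
There is an absolute constant $C$ such that, if $\pi,\sigma$ are independent uniformly random elements of a nonabelian finite simple group $G$, then
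\[
 \P\big(\diam(\pi,\sigma)\leq(\log|G|)^C\big)\longrightarrow1\qquad(|G|\to\infty).
\]
\end{theorem}

For alternating groups this is due to Babai and Hayes \cite{BH}; see also \cite{HSZ}. In bounded rank Babai's conjecture is known in full \cite{helfgott,BGT,PS}, and Breuillard, Green, Guralnick, and Tao \cite{BGGT} showed that random pairs even give expanders.

The remaining groups are the classical groups of large dimension $n$ over $\F_q$. The closest earlier work is that of Eberhard and Jezernik \cite{EJ}. They obtained diameter $q^2n^{O(1)}$ from $q^C$ random generators, and diameter $n^{O(1)}$ from three random generators of $\SL(n,p)$ for bounded primes $p$. Combined with results on generating sets containing a transvection, their work gives $n^{O(\log q)}$ for three random generators of a linear, unitary, or symplectic group \cite{GHS,eberhard}. For $\SL(n,q)$, Jezernik and Mi\v{s}\v{c}i\v{c} \cite{JM} have recently replaced the transvection by any element of bounded support. Short words of small support, however, are found in \cite{EJ} by taking a power whose size depends badly on $q$, and the search uses a third generator. We take a different route.

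\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. Let $G$ be $\SL(n,q)$, $\SU(n,q)$, $\Sp(n,q)$, or $\Omega^\epsilon(n,q)$, where $n\geq C$, and let $\pi,\sigma\in G$ be independent and uniformly random.
\begin{enumerate}
\item If $q\geq n^C$ then $\P\big(\diam(\pi,\sigma)>C\log|G|\big)\leq q^{-c}$.
\item For every $q$ we have $\P\big(\diam(\pi,\sigma)>n^C\log q\big)\leq e^{-c\sqrt{\log(nq)}}$.
\end{enumerate}
\end{theorem}

We do not assume that $\pi$ and $\sigma$ generate, and we use neither the classification of finite simple groups (CFSG) nor any description of maximal subgroups. Eberhard and Virchow \cite{EV} gave a CFSG-free proof of Dixon's conjecture for $\SL(n,q)$ and raised the problem of treating the other groups of Lie type. Together with \cite{BGGT}, Theorem~\ref{thm:main} solves that problem, although with a weaker bound on the probability than theirs.

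The proof runs as follows. A theorem of Bogolyubov type essentially reduces the problem to showing that a ball of the right radius has at least $|G|^{1-\delta}$ elements. We do not estimate the ball directly. Instead we compare $(\pi,\sigma)$ with other pairs, in one of two ways.

For large $q$ we show that a random pair grows nearly as fast as the \emph{best} pair. The size of a ball is bounded below by the rank of a huge matrix, whose entries are polynomials of moderate degree in the generators. The minors have far too large a degree for the Schwartz--Zippel lemma. But for the rank to halve, a minor must vanish to a very high order, and that is rare. It therefore suffices to construct one good pair by hand.

For small $q$ we compare $(u,y)$ with pairs $(u,ty)$, where $t$ commutes with $u$. These pairs agree on words in $u$ and $y^{-1}uy$. On suitable longer words they differ by products of conjugates of $t$, and we can make these products take a great many values. It follows that the balls cannot all be small, and hence that almost none of them is. A generator $u$ with a suitable centralizer is supplied by the $\pi\sigma^i$ trick of \cite{BBS,EV}.

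We have not been able to reach $O(\log|G|)$ for all $q$. Our method also gives no uniform spectral gap, and it does not settle Babai's conjecture for arbitrary generators.

\subsection{Notation}

From now on $G$ is one of the groups in Theorem~\ref{thm:main}, with $n$ even if $G$ is orthogonal and $q$ is even. We always assume that $n$ exceeds a large absolute constant. The natural module is $V=\F_Q^n$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. Thus $Q^{n^2/3}\leq|G|\leq Q^{n^2}$. The \emph{support} $\supp g$ is the least codimension of an eigenspace of $g$ over $\overline{\F}_q$. We write $B_\ell(x,y)$ for the set of values at $(x,y)$ of the words of length at most $\ell$. Implied constants are absolute unless a subscript indicates otherwise, and $c$ denotes a positive absolute constant.

If $V$ carries a form, a \emph{hyperbolic subspace of rank $r$} is a subspace $E=P\oplus P'$, where $P$ and $P'$ are totally singular of dimension $r$ and in perfect duality. We write $G(E)$ for $\SU(E)$, $\Sp(E)$, or $\Omega(E)$, acting trivially on $E^\perp$. For $r\geq3$ we regard $\SL(P)$ as a subgroup of $G(E)$, acting dually on $P'$.

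In the linear case we use the same language for a pair $P\leq V$, $P'\leq V^*$ in perfect duality. We then put $E=P$ and $E^*=P'$, let $E^\perp\leq V$ be the annihilator of $P'$, and let $G(E)=\SL(P)$ act trivially on $E^\perp$.

\section{Consequences of character bounds}

Our deepest input is the following theorem \cite{LT}.

\begin{theorem}[Larsen--Tiep]
For every irreducible character $\chi$ of $G$ and every $g\in G$,
\[
 |\chi(g)|\leq\chi(1)^{1-c\log|g^G|/\log|G|}.
\]
\end{theorem}

We combine it with three standard facts. Every nontrivial irreducible character has degree at least $q^{n/3}$ \cite{landazuri-seitz}. The sum $\sum_{\chi\neq1}\chi(1)^{-2}$ tends to $0$ as $|G|\to\infty$ \cite{LS05}. Finally, $|g^G|\geq q^{cn\supp g}$ (see \cite{LS99} or \cite[Section~6]{LT}). In particular, for $\chi\neq1$,
\begin{equation}\label{eq:ratio}
 \frac{|\chi(g)|}{\chi(1)}\leq\chi(1)^{-c(\supp g)/n}\leq q^{-c(\supp g)/3}.
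\end{equation}

\begin{lemma}\label{lem:mix}
There is an absolute integer constant $C_1$ such that, if $g\in G$ is noncentral and $m\geq C_1n/\supp g$, then a product of $m$ independent random conjugates of $g$ takes each value in $G$ with probability between $1/(2|G|)$ and $2/|G|$.
\end{lemma}

\begin{proof}
By the Frobenius formula the relative error is at most $\sum_{\chi\neq1}\chi(1)^2|\chi(g)/\chi(1)|^m$. By \eqref{eq:ratio} this is at most $\sum_{\chi\neq1}\chi(1)^{-2}\leq1/2$.
\end{proof}

\begin{lemma}\label{lem:opposite}
Let $U^+,U^-$ be the unipotent radicals of opposite parabolic subgroups of $G$, and suppose that $U^+$ contains an element of support at least $n/100$. Then $G=(U^+U^-)^{O(1)}$.
\end{lemma}

\begin{proof}
Call the parabolic subgroups $R^\pm$, and let $g\in G$. In a thick spherical building any two chambers have a common opposite, so $R^+$ and $gR^+g^{-1}$ have a common opposite. Since $U^\pm$ is transitive on the opposites of $R^\pm$, we have $gR^+g^{-1}=hR^+h^{-1}$ for some $h\in U^+U^-$. Thus $(U^+U^-)^3$ contains every conjugate of $U^+$, and Lemma~\ref{lem:mix} applies.
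\end{proof}

\begin{lemma}\label{lem:irreducible}
With probability $1-O(nq^{-n/3})$, the group $\langle\pi,\sigma\rangle$ is irreducible on $V$ and, if $G$ is symplectic and $q$ is even, preserves no quadratic form polarizing to the symplectic form.
\end{lemma}

\begin{proof}
A nontrivial transitive $G$-set $Y$ has at least $q^{n/3}$ points, and the expected number of points fixed by both $\pi$ and $\sigma$ is $1/|Y|$. In the presence of a form, a minimal invariant subspace is nondegenerate, totally singular, or a nonsingular line in characteristic $2$. So in every case there are only $O(n)$ orbits of subspaces to consider, and at most two orbits of quadratic forms.
\end{proof}

\section{Dense sets}

If $G$ is symplectic and $q$ is even, let $\tV$ be the orthogonal module of dimension $n+1$, which has a one-dimensional radical with quotient $V$. For a hyperbolic subspace $E$ of this module, $G(E)$ means $\Omega(E)$. In all other cases let $\tV=V$.

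\begin{proposition}\label{prop:dense}
There is an absolute constant $\delta>0$ such that, if $A\subset G$ is symmetric, $1\in A$, and $|A|\geq|G|^{1-\delta}$, then $A^{O(1)}$ contains $G(E)$ for some hyperbolic $E\leq\tV$ with $\dim E\geq0.9n$.
\end{proposition}

For $\SL(n,q)$ a sharper result was proved by Evra, Kindler, and Lifshitz \cite{EKL} using hypercontractivity; see also Porat \cite{porat}. Like them we pass to a set with no further density increment, but after that the classical bilinear estimate for character sums is enough.

\begin{lemma}\label{lem:products}
Let $X,Y,Z$ be $\F_Q$-spaces of dimensions $b,b,10b$, where $b\geq4$. Suppose $\mathcal A\subset\Hom(X,Z)$ and $\mathcal B\subset\Hom(Z,Y)$ have density at least $Q^{-\lambda}$. Then there are $K\leq X$ and $L\leq Y$, with $\dim K$ and $\codim L$ at most $\lambda/b$, such that every linear map $X\to L$ vanishing on $K$ has the form $\beta\alpha$ with $\alpha\in\mathcal A-\mathcal A$ and $\beta\in\mathcal B-\mathcal B$.
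\end{lemma}

\begin{proof}
Put $z=10b$. Choose $K\leq X$ of the largest dimension $k$ such that at least $Q^{-3kz/4}|\mathcal A|$ elements of $\mathcal A$ have the same restriction to $K$. Then $Q^{-3kz/4-\lambda}\leq Q^{-kz}$, so $k\leq\lambda/b$. Take all the elements with that restriction and subtract one of them. This gives a set $\mathcal A'\subset\mathcal A-\mathcal A$ of maps $X/K\to Z$. Let $\alpha\in\mathcal A'$ be random. By maximality, for linearly independent $v_1,\dots,v_r\in X/K$, the tuple $(\alpha v_i)_i$ takes no value with probability above $Q^{-3rz/4}$.

The same argument for the transposes gives $L$ and a set $\mathcal B'\subset\mathcal B-\mathcal B$ of maps $Z\to L$. For random $\beta\in\mathcal B'$ and linearly independent $\xi_1,\dots,\xi_r\in L^*$, the tuple $(\xi_i\beta)_i$ satisfies the same bound.

Fix a nontrivial additive character $\psi$ of $\F_Q$. Every nontrivial character of $\Hom(X/K,L)$ has the form $\phi\mapsto\psi(\sum_{i\leq r}\xi_i\phi v_i)$ for some $r\geq1$ and such $v_i,\xi_i$, and each $r$ accounts for at most $Q^{2rb}$ characters. By Cauchy--Schwarz and Parseval on $Z^r$,
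\[
 \Big|\mathbf E_{\alpha,\beta}\,\psi\Big(\sum_{i\leq r}(\xi_i\beta)(\alpha v_i)\Big)\Big|\leq Q^{rz/2}Q^{-3rz/4}=Q^{-5rb/2}.
\]
Since $\sum_{r\geq1}Q^{-rb/2}<1$, Fourier inversion shows that $\beta\alpha$ takes every value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Take a hyperbolic subspace of rank $12b$ with $b$ maximal. Split its two halves as $W_1\oplus\dots\oplus W_{12}$ and $W_{-1}\oplus\dots\oplus W_{-12}$, with $W_i$ of dimension $b$ and dual to $W_{-i}$. Let $|i|\neq|j|$, with $i,j>0$ in the linear case. Let $Z$ be the sum of the ten $W_l$ with $l>0$ and $l\neq|i|,|j|$. Inside $\SL(W_i\oplus W_j\oplus Z)\leq G$, identify $\Hom(W_j,Z)$, $\Hom(Z,W_i)$, and $\Hom(W_j,W_i)$ with subgroups by $\phi\mapsto1+\phi$.

The set $A^2$ has density at least $|A|/|G|\geq Q^{-\delta n^2}$ in every subgroup, and the commutator of $1+\beta$ and $1+\alpha$ is $1+\beta\alpha$. By Lemma~\ref{lem:products}, $A^{16}$ contains $\Hom(W_j/K_{ij},L_{ij})$, where $\dim K_{ij}$ and $\codim L_{ij}$ are $O(\delta n)$.

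Now choose subspaces $\overline W_i\leq W_i$, all of the same codimension $O(\delta n)$, with $\overline W_i$ and $\overline W_{-i}$ in perfect duality, such that $\overline W_i\leq L_{ij}$ and $\overline W_{-j}$ annihilates $K_{ij}$ for all the pairs $i,j$ above. To do so, intersect the boundedly many constraints and then pass to perfectly paired subspaces. The $\overline W_i$ determine a hyperbolic subspace $E$, of dimension at least $0.9n$ if $\delta$ is small. All the subgroups $U_{ij}=\Hom(\overline W_j,\overline W_i)$ of $G(E)$ lie in $A^{16}$.

Let $U^+$ be the unipotent radical of the stabilizer of $\overline W_1$ in $G(E)$. In the linear case it is the product of the $U_{1j}$. Otherwise there is one more factor, consisting of the maps $\overline W_{-1}\to\overline W_1$ which are alternating (orthogonal case), symmetric (symplectic case, $q$ odd), or skew-Hermitian (unitary case). Each such matrix has the form $M\mp M^*$, where $M^*$ is the transpose or conjugate transpose. It is therefore the commutator of an element of $U_{1,2}$ and an element of $U_{1,-2}$. Hence $U^+\subset A^{O(1)}$. The same holds for the opposite radical, and we apply Lemma~\ref{lem:opposite} to $G(E)$.
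\end{proof}

We fix this $\delta$ for the rest of the paper. The next lemma holds, with the same proof, in either $V$ or $\tV$.

\begin{lemma}\label{lem:span}
Let $E$ be hyperbolic with $\dim E\geq0.9n$. Let $g_1,\dots,g_k\in G$, where $k\geq1$, and suppose that $E+\sum g_iE$ is the whole module. In the linear case suppose also that $E^*+\sum g_iE^*=V^*$. Then every element of $G$ is a product of $O(k)$ elements of $G(E)\cup\{g_1^{\pm1},\dots,g_k^{\pm1}\}$.
\end{lemma}

\begin{proof}
Fix a hyperbolic subspace of $E$ of rank $\lfloor n/4\rfloor$, with halves $P,P'$. Since $E\cap g_iE$ has codimension at most $0.2n+2$, it too contains a hyperbolic subspace of this rank. (In the linear case we take its second half inside $E^*\cap g_iE^*$.) By Witt's lemma there is $h_i\in G(E)$ such that $E_i=h_ig_iE$ contains the fixed hyperbolic subspace. Put $E_0=E$. As $h_i$ acts trivially modulo $E$, the spaces $E_0,\dots,E_k$ still span the module. In the linear case the $E_i^*$ likewise span $V^*$.

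Suppose there is a form, and let $U^+$ be the unipotent radical of the stabilizer of $P$ in $G$. The map $g\mapsto(g-1)|_{P'}$ induces a surjective homomorphism
\begin{equation}\label{eq:radical}
 U^+\longrightarrow\Hom(P',P^\perp/P),
\end{equation}
whose kernel lies in $G(E)$. The image of $U^+\cap G(E_i)$ is $\Hom(P',(E_i\cap P^\perp)/P)$. Every $E_i$ contains $P\oplus P'$, so the spaces $E_i\cap P^\perp$ span $P^\perp$. Therefore $U^+\subset G(E_0)\cdots G(E_k)$. The same holds for the opposite radical, and Lemma~\ref{lem:opposite} finishes the proof.

In the linear case use the opposite radicals $1+P\otimes\op{Ann}P$ and $1+(\op{Ann}P')\otimes P'$. In the same way, each is the product of its intersections with the groups $G(E_i)$.
\end{proof}

\begin{corollary}\label{cor:dense}
If $x,y\in G$ satisfy the conclusion of Lemma~\ref{lem:irreducible} and $|B_\ell(x,y)|\geq|G|^{1-\delta}$, then $\diam(x,y)\ll n(\ell+n)$.
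\end{corollary}

\begin{proof}
Take $E$ from Proposition~\ref{prop:dense}. No proper $\langle x,y\rangle$-invariant subspace of $\tV$ contains $E$. Indeed, if $\tV\neq V$, such a subspace would be a complement to the radical and would give an invariant quadratic form on $V$. So $\tV$ is spanned by $O(n)$ translates of $E$ by words of length $O(n)$. In the linear case the same applies to $E^*$. Now use Lemma~\ref{lem:span}.
\end{proof}

\section{Large fields}

In this section we prove the first part of Theorem~\ref{thm:main}, in the following form.

\begin{theorem}\label{thm:large}
There is an absolute constant $C_0$ such that, for $q\geq n^{C_0}$, we have $\diam(\pi,\sigma)\ll\log|G|$ with probability at least $1-q^{-c}$.
\end{theorem}

\subsection{A transfer principle}

Choose $\F_q$-linear coordinates on $\End(\tV)$, so that $G\subset\F_q^d$ with $d\leq3n^2$. Given a space $\mathcal F$ of polynomials in these coordinates and a set $S\subset\F_q^d$, let $\rk_{\mathcal F}S$ be the dimension of the space of functions which $\mathcal F$ induces on $S$. The next proposition is in the spirit of the method of multiplicities \cite{DKSS}.

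\begin{proposition}\label{prop:transfer}
Let $\mathcal F$ consist of polynomials of degree at most $D$, where $D\geq1$. For every $x_0,y_0\in G$ and every $\ell\geq1$,
\[
 \P\Big(\rk_{\mathcal F}B_\ell(\pi,\sigma)<\tfrac12\rk_{\mathcal F}B_\ell(x_0,y_0)\Big)\ll\frac{n\ell D}{q}.
\]
Moreover, a polynomial of degree at most $D$ which is not identically zero on $G$ vanishes on a proportion $O(nD/q)$ of $G$.
\end{proposition}

\begin{proof}
Using a root subgroup, choose $X\neq0$ such that $X^2=0$ and $1+tX\in G$ for all $t\in\F_q$. Let $m=C_1n$, let $X_1,Y_1,\dots,X_m,Y_m$ be independent random $G$-conjugates of $X$, and put
\[
 x(t)=x_0\prod_{i=1}^m(1+tX_i),\qquad y(t)=y_0\prod_{i=1}^m(1+tY_i).
\]
These matrices and their inverses are polynomials in $t$ of degree at most $m$. By Lemma~\ref{lem:mix}, for each $t\neq0$ the pair $(x(t),y(t))$ takes every value in $G^2$ with probability at least $1/(4|G|^2)$.

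Let $K=\rk_{\mathcal F}B_\ell(x_0,y_0)$, which we may assume is positive. Choose $f_1,\dots,f_K\in\mathcal F$ and words $w_1,\dots,w_K$ of length at most $\ell$ such that the matrix
\[
 M(t)=\big(f_a(w_b(x(t),y(t)))\big)_{a,b}
\]
is invertible at $t=0$. Then $\det M(t)$ is a nonzero polynomial of degree at most $KDm\ell$. At each $t$ it vanishes to order at least the corank of $M(t)$. Hence, whatever the $X_i$ and $Y_i$ are, $M(t)$ has rank less than $K/2$ for at most $2Dm\ell$ values of $t$. Averaging over $t\neq0$ and over the $X_i,Y_i$ bounds the probability in question by $8Dm\ell/(q-1)$.

For the last statement, take $x_0$ with $f(x_0)\neq0$ and note that $f(x(t))$ has at most $Dm$ zeros.
\end{proof}

To compare rank with cardinality we use a standard estimate for Hilbert functions (cf.~\cite{NW}).

\begin{lemma}\label{lem:footprint}
Let $1\leq j\leq q$, and let $\mathcal F$ be the space of polynomials of degree less than $j$ in each variable. Then $(j/q)^d|S|\leq\rk_{\mathcal F}S\leq|S|$ for all $S\subset\F_q^d$.
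\end{lemma}

\begin{proof}
Fix a monomial order. The monomials which are not leading monomials of polynomials vanishing on $S$ form a basis for the functions on $S$. Their exponents form a down-set in $\{0,\dots,q-1\}^d$. Requiring one coordinate to be less than $j$ retains at least a proportion $j/q$ of a down-set, and leaves a down-set. Do this for each coordinate.
\end{proof}

\subsection{One good pair}

For special linear groups the following lemma is known \cite{kantor,KR}. We give a uniform construction, using the device of B.~H.~Neumann and H.~Neumann \cite{NN} of storing several generators at well-spaced positions along a cycle.

\begin{lemma}\label{lem:pair}
There are $x_0,y_0\in G$ with $\diam(x_0,y_0)\ll\log|G|$.
\end{lemma}

\begin{proof}
Write $V=V_1\perp\dots\perp V_h\perp V_0$, where $h$ is odd, $\dim V_0=O(1)$, and $V_1,\dots,V_h$ are hyperbolic of the same rank. Take this rank to be a constant large enough for Lemma~\ref{lem:mix} to apply to the groups $G_i=G(V_i\perp V_{i+1})$. Put $E=V_1\perp\dots\perp V_h$. Let $y_0$ permute $V_1,\dots,V_h$ cyclically. It belongs to a perfect group $A_h$ of isometries, so $y_0\in G$.

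By Babai, Kantor, and Lubotzky \cite{BKL}, the simple quotient of $G_1$ has a generating set of bounded size and diameter $O(\log q)$. Since its centre is bounded, so does $G_1$. The cubes generate $G_1$, so some commutator of two cubes is noncentral. By Lemma~\ref{lem:mix} every element of $G_1$ is a product of $O(1)$ conjugates of it. We may therefore take the generators to have the form $[g_{2i-1}^3,g_{2i}^3]$ for $1\leq i\leq s$, where $s=O(1)$. Put
\[
 x_0=z\prod_{i=1}^{2s}y_0^{2^i}g_iy_0^{-2^i},
\]
where $z$ is defined as follows. Embed four mutually orthogonal copies of $V_0$ in the sum of the blocks $V_j$ not used by the other factors. Then $A_5\leq G$ permutes $V_0$ and these copies, and $z$ is a $3$-cycle moving $V_0$. (If $V_0=0$, take $z=1$.) Thus $E+x_0E=V$, and dually in the linear case, while $z$ disappears from $x_0^3$.

For $i\neq j$, the equation $2^a-2^i=2^b-2^j$ forces $a=i$ and $b=j$, and all these numbers are even. Hence the only blocks on which both $y_0^{-2^i}x_0^3y_0^{2^i}$ and $y_0^{-2^j}x_0^3y_0^{2^j}$ act are $V_1$ and $V_2$, and their commutator is $[g_i^3,g_j^3]$. So the elements of $G_1$ have length $O(\log q)$ in $x_0,y_0$. Consequently the elements of
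\[
 \Sigma=G_1G_2\cdots G_{h-1}=G_1(y_0G_1)^{h-2}y_0^{-(h-2)}
\]
have length $O(n\log q)$.

Number the simple roots of $G(E)$ in the usual way. Let $X_j$ be the corresponding root subgroups and $n_j$ the standard representatives of the simple reflections. Then $X_j$ and $n_j$ lie in $G_{i(j)}$, where $i(j)$ is nondecreasing. In types $A$, $C$, and $D$ the longest element $w_0$ has a reduced word $j_1j_2\cdots$ made of $O(n)$ monotone runs. If $U$ is the product of the positive root subgroups, then
\[
 Un_{w_0}=(X_{j_1}n_{j_1})(X_{j_2}n_{j_2})\cdots\subset(\Sigma\cup\Sigma^{-1})^{O(n)}.
\]
Thus the elements of $U$ and of its opposite have length $O(n^2\log q)$. By Lemma~\ref{lem:opposite} so do those of $G(E)$, and by Lemma~\ref{lem:span} so do those of $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}

Take $x_0,y_0$ and $\ell\ll\log|G|$ with $B_\ell(x_0,y_0)=G$, and put $A=B_\ell(\pi,\sigma)$. We show that, for $C_0$ large, each of the following claims fails with probability at most $q^{-c}$.

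\begin{claim}
$|A|\geq|G|^{1-\delta}$.
\end{claim}

Apply Proposition~\ref{prop:transfer} to the space in Lemma~\ref{lem:footprint} with $j=\lceil q^{1-\delta/10}\rceil$. Except with probability $O(n^5q^{-\delta/10}\log q)$ we get
\[
 |A|\geq\tfrac12q^{-\delta d/10}|G|\geq\tfrac12|G|^{1-9\delta/10}\geq|G|^{1-\delta}.
\]

\begin{claim}
A polynomial of degree at most $3n$ which vanishes on $A$ vanishes on $G$.
\end{claim}

Let $\mathcal F_D$ be the space of all polynomials of degree at most $D$, and put $H(D)=\rk_{\mathcal F_D}G$. Since $H(3n^4)\leq(3n^4+1)^d<2^{n^3}$, there is some $D\in\{3n,6n,\dots,3n^4\}$ with $H(D)<2H(D-3n)$. Suppose $f$ is a counterexample to the claim. By the last part of Proposition~\ref{prop:transfer}, a nonzero function on $G$ of degree at most $D$ vanishes on less than half of $G$. So multiplication by $f$ is injective on the functions on $G$ of degree at most $D-3n$. Its image vanishes on $A$, whence
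\[
 \rk_{\mathcal F_D}A\leq H(D)-H(D-3n)<\tfrac12H(D).
\]
By Proposition~\ref{prop:transfer} this has probability $O(n^7q^{-1}\log q)$.

\medskip

Assume both claims hold. By Proposition~\ref{prop:dense} we have $G(E)\subset A^{O(1)}$ with $\dim E\geq0.9n$. Some $g\in G$ satisfies $E+gE=\tV$: this is clear in the linear case, and otherwise follows from the surjectivity of \eqref{eq:radical}. The condition is witnessed by a nonzero minor, which is a polynomial in $g$ of degree at most $n+1$. In the unitary case take its norm to $\F_q$. In the linear case multiply it by a minor witnessing $E^\perp\cap gE^\perp=0$, which is equivalent to $E^*+gE^*=V^*$. As above, the product is not identically zero on $G$.

By the second claim, the resulting polynomial is nonzero at some $g\in A$. Lemma~\ref{lem:span} with $k=1$ now gives $G=A^{O(1)}$. \qed

\section{Small fields}

In this section and the next we assume $q<n^{C_0}$.

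\subsection{A special class of elements}

Fix an integer $M>2/\delta$, and put $r=\lceil\sqrt{\log n}/\log q\rceil$. Then
\[
 Q^r\geq e^{\sqrt{\log n}},\qquad Q^{r^2}\leq n^{O(1)}.
\]
Write $V=H\perp H_0$, where $H$ is hyperbolic of rank $h$ with halves $P,P'$, and $H_0$ has dimension $O(r)$ and contains mutually orthogonal hyperbolic subspaces $E_1,\dots,E_M$ of rank $r+2$. Identify $P$ with $\F_{Q^h}$. For $\alpha$ of multiplicative order $N=(Q^h-1)/(Q-1)$, let $u_\alpha\in\SL(P)\leq G$ be multiplication by $\alpha$. Let $\frakC$ be the union of the conjugacy classes of the $u_\alpha$.

\begin{lemma}\label{lem:class}
We have $|\frakC|/|G|\geq n^{-O(1)}$. If $u\in\frakC$ and $0<|e|\leq2^{n/10}$, then every eigenspace of $u^e$ over $\overline{\F}_q$ has dimension $O(r)$.
\end{lemma}

\begin{proof}
The order of $\alpha^e$ exceeds $Q^{h/2}$, so $\alpha^e$ lies in no proper subfield. Thus $u_\alpha^e$ has distinct eigenvalues on $P$, and also on $P'$. This proves the second statement.

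If there is a form, the irreducible $\langle u_\alpha\rangle$-modules $P$ and $P'$ are not isomorphic. Otherwise a field automorphism, necessarily of order $2$, would invert $\alpha$, giving $N\leq Q^{h/2}+1$. So in every case an element of $C_G(u_\alpha)$ preserves $P$ and $H_0$ and is determined by its action on them. Hence $|C_G(u_\alpha)|\leq Q^{h+O(r^2)}$. Comparing eigenvalues shows that the $u_\alpha$ represent at least $\varphi(N)/(2h)\geq Q^hn^{-O(1)}$ classes.
\end{proof}

The aim of this section is the following.

\begin{proposition}\label{prop:small}
There is $\ell\leq n^{O(1)}$ such that, for every $u\in\frakC$ and uniformly random $y\in G$,
\[
 \P\big(|B_\ell(u,y)|<|G|^{1-\delta}\big)\ll e^{-\sqrt{\log n}}.
\]
\end{proposition}

\subsection{A lemma about trajectories}

We reveal a random element one value at a time, following Broder and Shamir \cite{broder-shamir} and Eberhard and Jezernik \cite{EJ}; compare also \cite[Section~2]{LT}. In the linear case, ``vector'' in this subsection means an element of $V$ or of $V^*$, and all subspaces of $V\oplus V^*$ are spanned by such vectors.

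Suppose $D$ is a subspace of dimension $d\leq n/5$ and $v\notin D$. Then the orbit of $v$ under the pointwise stabilizer of $D$ has size at least $Q^{n-d-3}$. When there is a form this follows from \cite[Lemma~2.4]{LT}, allowing a factor $2$ for the index of $\Omega$ in $\SO$. In the linear case, say with $v\in V$, choose $\xi\in V^*$ vanishing on $D\cap V$ with $\xi(v)=1$. Then use the transvections $1+z\otimes\xi$, where $z$ is annihilated by $\xi$ and by $D\cap V^*$.

It follows that, given the restriction to $D$ of a uniformly random $y\in G$, the vector $yv$ takes no value with probability above $Q^{-n+d+3}$. The same is true for $y^{-1}$, with $yD$ in place of $D$.

\begin{lemma}\label{lem:trajectory}
Let $k$ be even, let $c_1,\dots,c_{k-1}\in G$ have no eigenspace over $\overline{\F}_q$ of dimension above $\kappa$, and let
\[
 w=y^{-1}c_{k-1}\,y\,c_{k-2}\cdots c_2\,y^{-1}c_1\,y,
\]
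where $y$ and $y^{-1}$ alternate and $y\in G$ is uniformly random. If $v_1,\dots,v_s$ are linearly independent and $sk\leq n/5$, then for all $v_1',\dots,v_s'$ we have
\[
 \P(wv_i=v_i'\text{ for all }i)\leq Q^{-sn+O_s(k+\kappa)}.
\]
\end{lemma}

\begin{proof}
We apply the $k$ letters $y^{\pm1}$ in turn, maintaining a \emph{live} subspace of $\langle v_1,\dots,v_s\rangle$. Its defining property is that its current image meets trivially the subspace on which the next letter is already known. Initially everything is live.

Suppose the live subspace has dimension $l$. Reveal the images $z_1,\dots,z_l$, under the next letter, of a basis of its current image. Given the past, each value of $(z_1,\dots,z_l)$ has probability at most $Q^{-ln+O_s(k)}$. Unless this letter is the last, it is followed by some $c=c_i$ and then by its own inverse. That inverse is now known on $D+\langle z_1,\dots,z_l\rangle$, where $D$ has dimension at most $sk$ and was determined before this step. Let $j$ be the dimension of
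\[
 \{z\in\langle z_1,\dots,z_l\rangle:cz\in D+\langle z_1,\dots,z_l\rangle\}.
\]
We keep a complement of this subspace alive, so the live dimension drops by $j$.

Let us bound the conditional probability of a given drop $j\geq1$. After one of $Q^{O_s(1)}$ changes of basis, the $z_i$ satisfy
\[
 cz_i-\sum_{a=1}^lb_{ia}z_a=d_i\qquad(1\leq i\leq j)
\]
for one of $Q^{O_s(k)}$ choices of scalars $b_{ia}$ and vectors $d_i\in D$. Fix these choices and $z_{j+1},\dots,z_l$. Triangularizing $(b_{ia})_{i,a\leq j}$ over $\overline{\F}_q$ shows that the solutions $(z_1,\dots,z_j)$, if any, form an affine space of dimension at most $j\kappa$. The probability is therefore at most $Q^{-jn+O_s(k+\kappa)}$.

At the last letter, the $l$ remaining live vectors must reach prescribed values, which has probability at most $Q^{-ln+O_s(k)}$. The drops and this final $l$ add up to $s$. At most $s$ drops are nonzero, and there are at most $(k+1)^s$ patterns of drops. Multiplying the conditional probabilities and summing over the patterns gives the result.
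\end{proof}

\subsection{Bending}

Replacing $y$ by $ty$, where $t$ centralizes $u$, is a finite version of the bending deformation of Johnson and Millson \cite{johnson-millson}. It preserves both the distribution of $y$ and the element $y^{-1}uy$.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
We may assume $u=u_\alpha$. Let $P_i,P_i'$ be the halves of $E_i$, and let $T_i\leq\SL(P_i)$ be the group of transvections of $P_i$ with a fixed centre. The groups $T_i$ have order $Q^{r+1}$ and commute with $u$.

A nontrivial $t_i\in T_i$ is determined, equivariantly, by a pair of vectors $e_i\in P_i$ and $f_i\in P_i'$. Hence $|t_i^G|\leq Q^{2n}$. An element commuting with $t_i$ preserves $\langle e_i,f_i\rangle$, since this is the image of $t_i-1$ on $V$ (on $V\oplus V^*$ in the linear case).

Put $m=C_1n$ and $\gamma=1/(4C_1)$. For a small absolute constant $\varepsilon>0$, put $L=\lfloor\varepsilon n\rfloor$ and $R=Q^{\lceil3M/\varepsilon\rceil}\leq n^{O(1)}$. Let $\mathcal W$ be the set of $R^L$ words
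\[
 a=u^{i_1}(y^{-1}uy)\,u^{i_2}(y^{-1}uy)\cdots u^{i_L}(y^{-1}uy)\qquad(1\leq i_1,\dots,i_L\leq R).
\]
Take $\ell=m(L(R+3)+1)$. Call $y$ \emph{spreading} if, for every $\tau=(t_1,\dots,t_M)$ with $1\neq t_i\in T_i$, the tuple $a\tau a^{-1}$ takes at least $Q^{2Mn-\gamma n}$ values as $a$ runs over $\mathcal W$. Call $y$ \emph{slow} if $|B_\ell(u,y)|<|G|^{1-\delta}$.

\begin{claim}
A random $y$ is spreading with probability at least $1-Q^{-\gamma n/3}$.
\end{claim}

Fix $\tau$ and distinct $a,b\in\mathcal W$. After cancelling the common prefix, $b^{-1}a$ has the form in Lemma~\ref{lem:trajectory}, with $k\leq4L$ and with each $c_i$ equal to $u^e$ for some $0<|e|\leq R$. By Lemma~\ref{lem:class} we may take $\kappa=O(r)$. If $a\tau a^{-1}=b\tau b^{-1}$, then $b^{-1}a$ sends the $2M$ independent vectors $e_i,f_i$ to one of at most $Q^{4M}$ tuples.

So, for independent random $a,b\in\mathcal W$ and $y\in G$,
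\[
 \P(a\tau a^{-1}=b\tau b^{-1})\leq R^{-L}+Q^{-2Mn+O_M(L+r)}\leq Q^{-2Mn+\gamma n/2},
\]
provided $\varepsilon$ is small enough. By Markov's inequality, the conditional probability given $y$ is at most $Q^{-2Mn+\gamma n}$ for all but a proportion $Q^{-\gamma n/2}$ of $y$. The number of values is at least the reciprocal of this collision probability. There are only $n^{O(1)}$ choices of $\tau$, so the claim follows.

\begin{claim}
If $y$ is spreading and $1\neq t_i\in T_i$ for each $i$, then $y,t_1y,\dots,t_My$ are not all slow.
\end{claim}

Choose $\mathcal W_0\subset\mathcal W$ of size at least $Q^{2Mn-\gamma n}$ on which $a\mapsto a\tau a^{-1}$ is injective. Consider the words
\[
 w=a_1y\,a_2y\cdots a_my\qquad(a_1,\dots,a_m\in\mathcal W_0),
\]
which have length at most $\ell$. Replacing $y$ by $t_iy$ does not change the values of the $a_j$. So if $p_j$ is the value of $a_1y\cdots a_{j-1}y\,a_j$ at $(u,y)$, then
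\begin{equation}\label{eq:cocycle}
 w(u,t_iy)\,w(u,y)^{-1}=\prod_{j=1}^mp_jt_ip_j^{-1}\qquad(1\leq i\leq M).
\end{equation}

The sequence $(p_j\tau p_j^{-1})_{j\leq m}$ determines $a_1,a_2,\dots,a_m$ in turn, so there are $|\mathcal W_0|^m$ such sequences. By Lemma~\ref{lem:mix}, any one element of $G^M$ is the product of at most
\[
 (2/|G|)^M\prod_{i=1}^M|t_i^G|^m\leq(2/|G|)^MQ^{2Mnm}
\]
of them. Thus the tuple \eqref{eq:cocycle} takes at least $Q^{-\gamma nm}(|G|/2)^M$ values. This is at least $|G|^{M-1}$, because $\gamma nm=n^2/4$. On the other hand, the tuple is determined by the values of $w$ at the $M+1$ pairs. Hence
\[
 |B_\ell(u,y)|\prod_{i=1}^M|B_\ell(u,t_iy)|\geq|G|^{M-1}>|G|^{(1-\delta)(M+1)},
\]
which proves the claim.

\medskip

Let $S$ be the set of $y$ which are both spreading and slow. By the last claim, each $y\in S$ is, for some $i$, the only element of $S$ in the coset $T_iy$. Therefore $|S|\leq M|G|/Q^{r+1}$, and the proposition follows.
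\end{proof}

\section{Reaching the special class}

It remains to find a short word $u\in\frakC$ such that $(u,\sigma)$ is again a random pair. We use the second moment argument of \cite{BBS} and \cite[Section~2]{EV}, stopped after polynomially many steps. In place of the harmonic mean estimate of \cite{EV} we need only the following.

\begin{lemma}\label{lem:order}
With probability $1-O(n^{-1/2})$ we have $\supp\sigma^k>n^{1/3}$ for all $1\leq k\leq2^{n^{1/3}}$.
\end{lemma}

\begin{proof}
Suppose $\supp\sigma^k=s\leq n^{1/3}$. The dominant eigenvalue lies in $\F_Q$, so $\sigma^{k(Q-1)}$ is trivial on a subspace of codimension $s$. A further power, with exponent at most $Q^s$, is also trivial on the quotient, and so has order dividing the characteristic. Thus $\ord\sigma\leq kQ^{s+2}<q^{\sqrt n/4}$. It suffices to show that the semisimple part of $\sigma$ rarely has such a small order.

At the cost of a factor $2$ we may replace $\Omega$ by $\SO$ when $q$ is odd. Then $G$ is the group of rational points of a connected reductive group. For such a group, the probability of a conjugation-invariant property of the semisimple part equals the average, over $w$ in the Weyl group, of its probability in the maximal torus $T_w$ \cite{NP}.

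Here $w$ determines a uniformly random permutation of $\nu\geq(n-1)/2$ points. With probability $1-O(n^{-1/2})$ this permutation has a cycle of length $l\geq\sqrt\nu$. In that case $T_w$ has index at most $q+1$ in a product of cyclic groups, one of which has order $q^l\pm1$. So its exponent $e$ is at least $q^{\sqrt n/2}$. Projecting onto a cyclic quotient of order $e$, we see that a random element of $T_w$ has order below $\sqrt e$ with probability at most
\[
 \sum_{f\mid e,\ f<\sqrt e}\frac fe\ll e^{-1/3},
\]
by the divisor bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $q\geq n^{C_0}$ both parts follow from Theorem~\ref{thm:large}. So assume $q<n^{C_0}$. Put
\[
 \mu=|\frakC|/|G|,\qquad\eta=e^{-\frac12\sqrt{\log n}},\qquad I=\lceil1/(\mu\eta)\rceil.
\]
By Lemma~\ref{lem:class} we have $I\leq n^{O(1)}$.

Condition on the conjugacy class of $\sigma$, and suppose it satisfies the conclusion of Lemma~\ref{lem:order}. Each $\pi\sigma^i$ lies in $\frakC$ with probability $\mu$. For $1\leq i<j\leq I$, the Frobenius formula and \eqref{eq:ratio} give
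\[
 \P(\pi\sigma^i,\pi\sigma^j\in\frakC)=\sum_\chi|\langle1_\frakC,\chi\rangle|^2\,\frac{\chi(\sigma^{j-i})}{\chi(1)}\leq\mu^2+\mu\,2^{-cn^{1/3}}.
\]
By Chebyshev's inequality and Lemma~\ref{lem:order}, the unconditional probability that no $\pi\sigma^i$ with $1\leq i\leq I$ lies in $\frakC$ is at most
\[
 \frac1{I\mu}+\frac{2^{-cn^{1/3}}}{\mu}+O(n^{-1/2})\ll\eta.
\]

For each $i$ the pair $(\pi\sigma^i,\sigma)$ is uniformly distributed in $G^2$. By Proposition~\ref{prop:small}, the probability that some $i\leq I$ has both $\pi\sigma^i\in\frakC$ and $|B_\ell(\pi\sigma^i,\sigma)|<|G|^{1-\delta}$ is $O(I\mu\eta^2)=O(\eta)$. Since $B_\ell(\pi\sigma^i,\sigma)\subset B_{(I+1)\ell}(\pi,\sigma)$, we conclude that
\[
 |B_{(I+1)\ell}(\pi,\sigma)|\geq|G|^{1-\delta}
\]
with probability $1-O(\eta)$. Lemma~\ref{lem:irreducible} and Corollary~\ref{cor:dense} now give $\diam(\pi,\sigma)\leq n^{O(1)}$ with probability $1-O(\eta)$.
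\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By CFSG, a sufficiently large nonabelian finite simple group is alternating, or of Lie type and absolutely bounded rank, or a central quotient of a group covered by Theorem~\ref{thm:main}. With probability tending to $1$, a random pair in $A_n$ has diameter $n^{O(1)}$ by \cite{BH}, and a random pair in bounded rank has diameter $O(\log|G|)$ by \cite{BGGT}. In the last case apply Theorem~\ref{thm:main}(2), noting that $\log|G|\asymp n^2\log q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBS} L.~Babai, R.~Beals, and \'A.~Seress, \emph{On the diameter of the symmetric group: polynomial bounds}, Proc. SODA (2004).

\bibitem{BH} L.~Babai and T.~P. Hayes, \emph{Near-independence of permutations and an almost sure polynomial bound on the diameter of the symmetric group}, Proc. SODA (2005).

\bibitem{BKL} L.~Babai, W.~M. Kantor, and A.~Lubotzky, \emph{Small-diameter Cayley graphs for finite simple groups}, European J. Combin. 10 (1989).

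\bibitem{BS} L.~Babai and \'A.~Seress, \emph{On the diameter of permutation groups}, European J. Combin. 13 (1992).

\bibitem{BGGT} E.~Breuillard, B.~Green, R.~Guralnick, and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).

\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).

\bibitem{broder-shamir} A.~Broder and E.~Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. FOCS (1987).

\bibitem{dixon} J.~D. Dixon, \emph{The probability of generating the symmetric group}, Math. Z. 110 (1969).

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).

\bibitem{eberhard} S.~Eberhard, \emph{Diameter of classical groups generated by transvections}, arXiv:2308.07086.

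\bibitem{EJ} S.~Eberhard and U.~Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022).

\bibitem{EV} S.~Eberhard and S.-C. Virchow, \emph{Random generation of the special linear group}, arXiv:1903.11892.

\bibitem{EKL} S.~Evra, G.~Kindler, and N.~Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, arXiv:2404.00641.

\bibitem{GHS} M.~Garonzi, Z.~Halasi, and G.~Somlai, \emph{On the diameter of Cayley graphs of classical groups with generating sets containing a transvection}, arXiv:2203.03323.

\bibitem{helfgott} H.~A. Helfgott, \emph{Growth and generation in $\SL_2(\mathbf Z/p\mathbf Z)$}, Ann. of Math. 167 (2008).

\bibitem{HSZ} H.~A. Helfgott, \'A.~Seress, and A.~Zuk, \emph{Random generators of the symmetric group: diameter, mixing time and spectral gap}, J. Algebra 421 (2015).

\bibitem{JM} U.~Jezernik and M.~Mi\v{s}\v{c}i\v{c}, \emph{Diameter of $\SL_n(\F_q)$ with generating sets containing an element of bounded support}, arXiv:2612.39918.

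\bibitem{johnson-millson} D.~Johnson and J.~J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem{kantor} W.~M. Kantor, \emph{Some large trivalent graphs having small diameters}, Discrete Appl. Math. 37/38 (1992).

\bibitem{KL} W.~M. Kantor and A.~Lubotzky, \emph{The probability of generating a finite classical group}, Geom. Dedicata 36 (1990).

\bibitem{KR} M.~Kassabov and T.~R. Riley, \emph{Diameters of Cayley graphs of Chevalley groups}, European J. Combin. 28 (2007).

\bibitem{landazuri-seitz} V.~Landazuri and G.~M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem{LT} M.~Larsen and P.~H. Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024); arXiv:2403.09046.

\bibitem{LS95} M.~W. Liebeck and A.~Shalev, \emph{The probability of generating a finite simple group}, Geom. Dedicata 56 (1995).

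\bibitem{LS99} M.~W. Liebeck and A.~Shalev, \emph{Simple groups, permutation groups, and probability}, J. Amer. Math. Soc. 12 (1999).

\bibitem{LS05} M.~W. Liebeck and A.~Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).

\bibitem{NN} B.~H. Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959).

\bibitem{NW} Z.~Nie and A.~Y. Wang, \emph{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}, J. Combin. Theory Ser. A 134 (2015).

\bibitem{NP} A.~C. Niemeyer and C.~E. Praeger, \emph{Estimating proportions of elements in finite groups of Lie type}, J. Algebra 324 (2010).

\bibitem{porat} E.~Porat, \emph{On diameters of Cayley graphs over special linear groups}, arXiv:2409.06929.

\bibitem{PS} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).

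\end{thebibliography}

\end{document}
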